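\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\RM}{\mathrm{RM}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ol}{\overline}

\title{Hamilton cycles in weighted random graphs\\ under weak expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the random graph process with rate matrix $R$, each edge $uv$ appears after an independent exponential time of rate $R(u,v)$. Write $G\in\cA_k$ if $G$ has a $k$-regular spanning subgraph that decomposes into Hamilton cycles and at most one perfect matching. Under a weak expansion condition on $R$, we show that with high probability the process enters $\cA_k$ at the moment its minimum degree reaches $k$, for all $k\le c\ln n$. On $(n,d,\mu)$-graphs we obtain this for any $\mu\le(1-\e)d$, $d\ge d_0(\e)$ and $k\le(1-\e)d$. The main ingredient is a deterministic theorem on digraphs, which proves the conjecture that all such graphs are Hamiltonian. We show that they in fact contain $d/2-O_\e(1)$ edge-disjoint Hamilton cycles.
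\end{abstract}

\section{Introduction}

A Hamiltonian graph has minimum degree at least two, and in random graphs this tends to be the only obstruction. Koml\'os and Szemer\'edi~\cite{KS} proved this for $G_{n,p}$. Bollob\'as~\cite{Bol} and Ajtai, Koml\'os and Szemer\'edi~\cite{AKS} proved it in hitting time form. More generally, write $G\in\cA_k$ if $G$ has a $k$-regular spanning subgraph that decomposes into Hamilton cycles and at most one perfect matching. Whenever we discuss $\cA_k$ on $n$ vertices we assume that $kn$ is even. For an increasing graph process, let $\tau_k$ be the first time the minimum degree is at least $k$, and $\tau_{\cA_k}$ the first time $\cA_k$ holds. Clearly $\tau_k\le\tau_{\cA_k}$. Bollob\'as and Frieze~\cite{BF} showed that for fixed $k$ equality holds with high probability (whp) when the edges of $K_n$ arrive in random order. The corresponding packing problem for $G_{n,p}$ with growing degrees was solved in \cite{KKO,KSam,KO}.

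One may replace $K_n$ by a sparse host graph $\Gamma_n$. The most studied hosts are the $(n,d,\mu)$-graphs, which are the $d$-regular graphs on $n$ vertices whose nontrivial eigenvalues lie in $[-\mu,\mu]$. After work of Frieze and Krivelevich~\cite{FK} and of Alon and Krivelevich~\cite{AK}, Johansson~\cite{Joh} proved that $\tau_{\cA_k}=\tau_k$ whp if $k=O(1)$ and $\mu\le d(d/n)^\alpha$ for a constant $\alpha>0$. Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov~\cite{DMMPS} later showed that $\mu\le d/C$ forces a Hamilton cycle when $C$ is a large constant. Building on this, Chen, Chen, Im and Wang~\cite{CCIW} obtained the hitting time result for $\mu\le d/C$ and $k\le c\min\{d,\ln n\}$, where $c$ is a small constant. We allow any constant spectral gap and almost every $k$.

\begin{theorem}\label{thm:reg}
For every $\e>0$ there is a $d_0$ with the following property. If $\Gamma_n$ is an $(n,d,\mu)$-graph with $d\ge d_0$ and $\mu\le(1-\e)d$, and $1\le k=k(n)\le(1-\e)d$, then whp the random graph process on $\Gamma_n$ satisfies $\tau_{\cA_k}=\tau_k$.
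\end{theorem}

The main theorem of \cite{Joh} is about a weighted process. A \emph{rate matrix} is a symmetric non-negative matrix $R$ with zero diagonal, indexed by $V=[n]$. Each pair $uv$ receives an independent exponential time of rate $R(u,v)$, and $G_R(t)$ consists of the pairs with time at most $t$. Write $R(A,B)=\sum_{u\in A,v\in B}R(u,v)$, $d_R(A)=R(A,V)$, and $\|R\|$ for the largest entry. Let $M(u,v)=R(u,v)/d_R(u)$, and let $\lambda(R)$ be the largest absolute value of a nontrivial eigenvalue of $M$. Johansson proved that $\tau_{\cA_k}=\tau_k$ whp for $k=O(1)$ and $R\in\RM$. This means that for some $d=d(n)$ and constants $0\le\alpha<1/2$ and $b,\gamma>0$,
\begin{equation}\label{eq:RM}
\begin{gathered}
\lambda(R)=o(1),\qquad \lambda(R)\le(n\|M\|)^{-\alpha-\gamma},\qquad \|R\|\le dn^{-\gamma},\\
\min_u d_R(u)\ge d,\qquad d_R(V)\le bdn,\qquad
\frac{d_R(A)}{d_R(V)}\le b\Big(\frac{|A|}{n}\Big)^{1-2\alpha}\ \text{ for all }A\subseteq V.
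\end{gathered}
\end{equation}
We work with a robust form of Hall's condition, a sparse analogue of the robust expansion of K\"uhn, Osthus and Treglown~\cite{KOT}. A \emph{line sum} is a row sum or a column sum.

\begin{definition}\label{def:exp}
A non-negative $n\times n$ matrix $P$ is a \emph{$(d,\e)$-expander} if its line sums are at most $d$, and for every set $A$ of rows and every set $B$ of columns,
\begin{equation}\label{eq:E}
P(A,B)\ge \e d\,\big(|A|+|B|-n+\e\min\{|A|,|B|\}\big).
\end{equation}
A graph or digraph is a $(d,\e)$-expander if its adjacency matrix is one.
\end{definition}

Our result for the weighted process is the following.

\begin{theorem}\label{thm:main}
Suppose that the rate matrix $R$ satisfies one of the following:
\begin{enumerate}[(i)]
\item $R$ is a $(d,\e)$-expander for some $d=d(n)$ and constant $\e>0$, and $\|R\|=O(d/\ln n)$;
\item $R\in\RM$.
\end{enumerate}
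Then there is a constant $c>0$ such that whp $G_R(t)$ satisfies $\tau_{\cA_k}=\tau_k$ for all $k\le c\ln n$.
\end{theorem}

If the row sums of $R$ are equal, the expansion in (i) follows from $\lambda(R)\le1-\Omega(1)$; see Lemma~\ref{lem:suff}. For unequal row sums such a gap is not enough. To see this, give rate $a$ to the pairs inside a set $A$ of size $0.6n$, and rate $1$ to all other pairs. For $a=0$ we have $\lambda(R)=0.6+o(1)$, but no Hamilton cycle ever appears. The choice $a=0.01$ shows that the range of $k$ is optimal up to the constant $c$. Here (i) holds, but if $C\ln n\le k=o(n)$ with $C$ large, then whp $\tau_k\le3k/n$. At that time $A$ spans fewer than the $kn/10$ edges that a $k$-regular spanning subgraph needs.

Both theorems rest on a deterministic result.

\begin{theorem}\label{thm:det}
There is an absolute constant $K_0$ such that for $0<\e\le1/2$ and $d\ge\e^{-K_0}$, every digraph that is a $(d,\e)$-expander has a directed Hamilton cycle.
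\end{theorem}

\begin{corollary}\label{cor}
Let $0<\e\le1/2$, and let $\Gamma$ be an $(n,d,\mu)$-graph with $\mu\le(1-\e)d$.
\begin{enumerate}[(i)]
\item If $d\ge\e^{-2K_0}$, then $\Gamma$ is Hamiltonian.
\item $\Gamma$ has at least $d/2-C$ edge-disjoint Hamilton cycles, where $C$ depends only on $\e$.
\end{enumerate}
\end{corollary}

Part (i) proves a folklore conjecture recorded by M\"uyesser~\cite{Muy}, which asks for any degree bound depending only on $\e$. Brada\v{c} and Janzer~\cite{BJ} proved Hamiltonicity for $d\ge(\e^{-1}\ln n)^{10^9}$, and M\"uyesser for $d\ge C\e^{-6}\ln^3n$. Part (ii) improves a theorem of Dragani\'c, Kim, Lee, Munh\'a Correia, Pavez-Sign\'e and Sudakov~\cite{DKL}, who found $(1-\eta)d/2$ cycles when $\mu\le d/C(\eta)$. They conjecture that for even $d$ and large $d/\mu$ there is a full Hamilton decomposition. This would be the case $k=d$ of Theorem~\ref{thm:reg}. We do not prove it, and we leave the hitting time problem open for $k=(1-o(1))d$.

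\section{Proof outline}

We identify graphs and digraphs with their adjacency matrices. Digraphs may have loops and pairs of opposite edges, and their paths and cycles are directed. We write $D[Z,Z']$ for the submatrix with rows $Z$ and columns $Z'$, and $\ol B$ for the complement of $B$. Definition~\ref{def:exp} is invariant under permuting the columns. This is what allows us to contract prescribed paths before applying Theorem~\ref{thm:det}.

\subsection{Exceptional vertices}

At time $\tau_k$ a few vertices have unusual degrees. We set them aside.

\begin{definition}
A set $S$ of vertices is \emph{$(k,K)$-scattered} in a graph $G$ if
\begin{enumerate}[(a)]
\item every ball of radius two contains at most $K$ vertices of $S$, and
\item every $u\in S$ either has degree at least $k+3K$, or has degree at least $k$ and distance at least three from the rest of $S$.
\end{enumerate}
\end{definition}

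After a Hamilton cycle is removed, such a set is $(k-2,K)$-scattered.

\begin{lemma}\label{lem:greedy}
Let $\e\le1/2$, and let $d$ be large in terms of $\e$ and $K$. Suppose $S$ is $(k,K)$-scattered in $G$, some spanning subgraph $G_0$ of $G-S$ is a $(d,\e)$-expander, and $k\le\e^2d/200$. Then $G\in\cA_k$.
\end{lemma}

\begin{proof}
We remove $\lfloor k/2\rfloor$ Hamilton cycles one at a time. For each cycle, greedily choose disjoint paths $a_uub_u$ ($u\in S$) of unused edges with $a_u,b_u\notin S$. This is possible since $S$ is scattered. From $G_0$ delete the used edges, the rows $a_u$ and the columns $b_u$. Every remaining line sum drops by at most $k+K$, so by Lemma~\ref{lem:stable} below we obtain a $(d,\e^2/100)$-expander. Regard row $b_u$ and column $a_u$ as one vertex. Theorem~\ref{thm:det} then gives a Hamilton cycle of $G$ through all the chosen paths.

If $k$ is odd, we finally choose disjoint unused edges $ua_u$ ($u\in S$) with $a_u\notin S$. In the same way, the unused edges contain a Hamilton cycle on the other vertices, and hence a perfect matching.
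\end{proof}

This is enough for Theorem~\ref{thm:main}. For Theorem~\ref{thm:reg} we need to use almost all the edges. The following is proved in Section~\ref{sec:pack}.

\begin{proposition}\label{prop:pack}
For every $\e>0$ there is an $\alpha>0$, and for every $K$ there is a $C=C(\e,K)$, such that the following holds whenever $r\ge k+C$. Suppose $S$ is $(k,K)$-scattered in $G$, the graph $G-S$ is a $(2r,\e)$-expander, and $d_G(v)=r\pm\alpha(r-k)$ for all $v\notin S$. Then $G\in\cA_k$.
\end{proposition}

By Lemma~\ref{lem:suff}(i), Corollary~\ref{cor} follows from Theorem~\ref{thm:det} and from Proposition~\ref{prop:pack} with $S=\emptyset$ and $r=d$. Section~\ref{sec:process} verifies the hypotheses of Lemma~\ref{lem:greedy} and Proposition~\ref{prop:pack} at time $\tau_k$.

\subsection{The high-level argument}

To prove Theorem~\ref{thm:det} we reserve a structure that can close any family of paths between its terminals into one cycle. We cover the remaining vertices by such paths, using perfect matchings between consecutive layers. This plan comes from the sorting network method \cite{HMMP,DMMPS,Muy}. The structures used there have $o(n)$ terminals, so the number of layers, and with it the degree, would have to grow with $n$. We build a structure with $\Omega(n)$ terminals.

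Joining one prescribed pair of vertices may cost $\ln n$ vertices. Joining two sets of size $s$, with no control over the pairing, costs only $O(\ln(n/s))$ vertices per path. Our main observation is that uncontrolled connections suffice. Take an acyclic network of alternating paths, and thread its matching edges onto $s$ paths in topological order. Whatever pairings the connections produce, switching along alternating paths cannot create a cycle. Three such networks turn any $m$ paths into about $2m/3$ paths between new terminals, using $O_\e(m\ln^2(n/m))$ vertices. This cost is summable over a geometric sequence of values of $m$. The recursion is modelled on Pippenger's superconcentrators~\cite{Pip}.

Sections~\ref{sec:trees}--\ref{sec:finish} carry this out. We do not use the theorem of \cite{DMMPS}.

\section{Preliminaries}\label{sec:prelim}

The lemmas of this section are proved in Section~\ref{sec:proofs}. Throughout, $0<\e\le1/2$.

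\subsection{Expanders}

All line sums of a $(d,\e)$-expander are at least $\e d$. It is also a $(d,\e/C)$-expander and a $(Cd,\e/C)$-expander for every $C\ge1$. By Hall's theorem, a $0/1$ expander has a perfect matching between its rows and columns. Define
\[
\partial_P(A,B)=P(A,\ol B)+P(\ol A,B),\qquad
\Phi(P)=\min_{0<|A|+|B|\le n}\frac{\partial_P(A,B)}{|A|+|B|}.
\]

\begin{lemma}\label{lem:suff}
Let $P$ be a non-negative square matrix.
\begin{enumerate}[(i)]
\item If all line sums equal $d$ and the second singular value is at most $(1-\e)d$, then $P$ is a $(d,\e/2)$-expander.
\item If $P$ is a $(d,\e)$-expander then $\Phi(P)\ge\e^2d/2$. Conversely, if $\Phi(P)\ge\phi r$ with $0<\phi\le1$, and all line sums are $(1\pm\phi/10)r$, then $P$ is a $(2r,\phi/20)$-expander.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:stable}
Let $P$ be a $(d,\e)$-expander, let $\e'=\e^2/100$, and let $Q\ge0$ satisfy $\|Q-P\|_{\op}\le\e'd$. Obtain $Q'\ge0$ from $Q$ by deleting equally many rows and columns and decreasing entries. Suppose each line sum of $Q'$ is at most $d$, and at least the corresponding line sum of $P$ minus $\e'd$. Then $Q'$ is a $(d,\e')$-expander.
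\end{lemma}

\begin{lemma}\label{lem:flow}
Let $P$ be a $(d,\e)$-expander and $0<h\le\e d$. Prescribe row and column sums in $[(1-\e/4)h,h]$, with equal totals. Then some matrix $0\le W\le P$ has these line sums. If $P$ and the prescribed sums are integral, then $W$ can be taken integral.
\end{lemma}

\subsection{Splitting an expander}

\begin{lemma}\label{lem:part}
Let the digraph $D$ on $V$ be a $(d,\e)$-expander. Put $\eta=\e^3/10^4$, and suppose $d\ge\eta^{-40}$ and $L\le d^{1/20}$. Let $\mathcal Q$ be a family of subsets of $V$ of size at most $d$, with no vertex in more than $d$ of them. Then $V$ has a partition into classes $C_1,\dots,C_L$, with sizes differing by at most one, such that the following hold.
\begin{enumerate}[(i)]
\item $|Q\cap C_i|=|Q|/L\pm d^{3/4}$ for all $Q\in\mathcal Q$ and all $i$.
\item For $j\ge1$, call $Z$ a \emph{$j$-set} if it contains $j$ classes and meets at most $(1+\eta)j$ classes. If $Z,Z'$ are $j$-sets of equal size, then $D[Z,Z']$ is a $(2jd/L,\eta)$-expander.
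\end{enumerate}
One partition can be chosen to work for two such digraphs on $V$, with the same $d$ and each with its own $\e$.
\end{lemma}

\begin{lemma}\label{lem:sample}
Let $G$ be a graph of maximum degree at most $2r$, with $r$ large, and let $0<\theta<1$. Some spanning subgraph $G_1$ satisfies, for all $v$, $A$ and $B$,
\[
d_{G_1}(v)=\theta d_G(v)\pm r^{2/3},\qquad
\partial_{G_1}(A,B)=\theta\partial_G(A,B)\pm r^{2/3}(|A|+|B|).
\]
\end{lemma}

\subsection{Joined subdivisions}

Fix $\beta=10^{-6}$. A digraph on $N$ vertices is \emph{joined} if there is an edge from $A$ to $B$ whenever $|A|,|B|\ge\beta N$.

\begin{lemma}\label{lem:joined}
Let $\e$ be smaller than a suitable absolute constant, and let $d\ge\e^{-80}$. Every $n$-vertex digraph that is a $(d,\e)$-expander contains a subdivision of a joined digraph $H$ with at least $\e^{21}n$ vertices and at most $n$ edges. All edges of $H$ are replaced by paths of the same odd length, which is at most $\e^{-8}$.
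\end{lemma}

\subsection{Quoted results}

Besides the Chernoff--Hoeffding bounds and the local lemma, we use the following.
\begin{itemize}
\item \emph{Cheeger's inequality} (see \cite{LP}). A reversible Markov chain with bottleneck ratio $\phi$ has second largest eigenvalue at most $1-\phi^2/2$.
\item \emph{Finner's inequality}~\cite{Fin}. Suppose the pairs of $V$ carry independent variables, and $f_v\ge0$ depends only on the pairs containing $v$. Then $\mathbb E\prod_vf_v\le\prod_v(\mathbb Ef_v^2)^{1/2}$. In particular, a random graph with independent edges satisfies
\begin{equation}\label{eq:finner}
\Pr\{\delta(G)\ge k\}\le\exp\Big(-\frac12\sum_v\Pr\{d_G(v)<k\}\Big).
\end{equation}
\item \emph{Spectral concentration} \cite[Corollary 3.12 and Remark 3.13]{BvH}. If a random graph $G$ has independent edges and expected degrees at most $d$, then whp
\begin{equation}\label{eq:bvh}
\|G-\mathbb EG\|_{\op}=O(\sqrt{d+\ln n}).
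\end{equation}
\item \emph{Beck--Fiala rounding}~\cite{BeF}. Weights in $[0,1]$ on the edges of a graph can be rounded to $0$ or $1$, with zero weights unchanged, so that the total at each vertex changes by at most $2$.
\end{itemize}

\section{Trees in joined digraphs}\label{sec:trees}

In this section $H$ is a joined digraph on $N\ge1/\beta$ vertices, and $b=\lceil\beta N\rceil\le2\beta N$.

\subsection{Growing and pruning}

The next lemma is a version of the method of Friedman and Pippenger~\cite{FP}, with deletion of leaves as in \cite{DKN}.

\begin{lemma}\label{lem:FP}
There is a set $U\subseteq V(H)$ with $|U|\ge N/5$ and the following property. One can maintain an out-forest and an in-forest in $H$, both with root set $U$, otherwise disjoint, and initially edgeless, under any sequence of requests of two kinds:
\begin{itemize}
\item give a specified vertex of one forest a new child;
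\item delete a specified non-root leaf.
\end{itemize}
The only restrictions are that each forest always has at most $N/5$ edges, and that no vertex has more than $32$ children in one forest.
\end{lemma}

\begin{proof}
Split $V(H)$ into sets $U_0,W_0,W_0'$ of size at least $N/4$. We treat the out-forest using $W_0$. The in-forest is symmetric and uses $W_0'$.

Let $B\subseteq U_0\cup W_0$ be maximal subject to $|B|\le3b$ and $|N^+(B)\cap W_0\setminus B|\le32|B|$. If $|B|\ge b$, the last set has size at least $N/4-4b>96b$. Hence $|B|<b$. Put $W=W_0\setminus B$, and obtain $U$ from $U_0$ by deleting $B$ and its analogue for the in-forest. By maximality, $|N^+(X)\cap W|\ge32|X|$ for all $X\subseteq U\cup W$ with $|X|\le2b$.

The out-forest $T$ will lie in $U\cup W$. Let $c(x)$ be the number of children of $x$, taken to be $0$ outside $T$. For all $X$ as above we maintain
\[
f(X):=|N^+(X)\cap W\setminus V(T)|-\sum_{x\in X}(32-c(x))\ge0 .
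\]
This holds initially, and deleting a leaf does not decrease $f$.

Call $X$ tight if $f(X)=0$. If $b\le|X|\le2b$ then $f(X)\ge N/4-N/5-66b>0$, so tight sets have size less than $b$. Since $f$ is submodular, the union of two tight sets is tight. Suppose $x$ needs a child, and let $X$ be the union of all tight sets avoiding $x$. As $f(X\cup\{x\})\ge0$ and $c(x)<32$, the vertex $x$ has an out-neighbour in $W\setminus(V(T)\cup N^+(X))$. Make it the new child. Then $f$ drops by at most one, and only on sets that avoid $x$ and were not tight.
\end{proof}

We fix $U$ as in Lemma~\ref{lem:FP}. A \emph{demand} is a pair $(X,Y)$ of vertex sets of equal size. It is \emph{met} by $|X|$ disjoint paths from $X$ to $Y$, with any pairing. Connections of short average length, as in the next lemma, also appear in \cite{DKL}.

\begin{lemma}\label{lem:wires}
Let $(X_i,Y_i)$ be demands of sizes $k_i\ge1$, where all the sets are disjoint subsets of $U$. If $\sum_ik_i\log_2(6N/k_i)\le N/10$, then all the demands can be met by disjoint paths in $H$.
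\end{lemma}

\begin{proof}
Find the paths one at a time. Suppose $k$ vertices remain on each side of the current demand. Choose $k'=\min\{k,b\}$ of them on each side. Grow complete binary out-trees and in-trees, respectively, of depth $\lceil\log_2(b/k')\rceil\le\log_2(2N/k)$ from them. This adds at most $4b$ edges to each forest and gives at least $b$ leaves on each side. Some edge goes from an out-leaf to an in-leaf. Keep the resulting path and prune the rest of the new trees. In each forest, the $i$th demand leaves at most $\sum_{k\le k_i}\log_2(2N/k)\le k_i\log_2(6N/k_i)$ edges. So the restrictions of Lemma~\ref{lem:FP} hold throughout.
\end{proof}

\subsection{Networks at every scale}

A \emph{network from $X$ to $Y$} is an acyclic digraph containing the disjoint sets $X$ and $Y$, in which no edge enters $X$, leaves $Y$, or goes directly from $X$ to $Y$. Its other vertices are \emph{inner}. Put
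\[
m_0=30,\qquad m_i=\lfloor3m_{i-1}/2\rfloor,\qquad s_i=\lfloor m_{i-1}/30\rfloor .
\]

\begin{lemma}\label{lem:net}
Let $\theta$ be smaller than a suitable absolute constant. Suppose $\theta n\le N\le n$, $e(H)\le n$ and $\theta^4n\ge30$. Let $\ell$ be minimal with $m_\ell\ge\theta^4n$. Then $H$ contains disjoint sets $X_i,Y_i$ of size $m_i$ for $0\le i\le\ell$, two further vertices $x_*,y_*$, and the following networks.
\begin{enumerate}[(a)]
\item At level $0$, a path of odd length at least three from each vertex of $X_0\cup\{x_*\}$ to each vertex of $Y_0\cup\{y_*\}$.
\item At level $1\le i\le\ell$, a network $\cJ_i$ from $X_i$ to $Y_i$. Any $A\subseteq X_i$ and $B\subseteq Y_i$ are linked in $\cJ_i$ by more than $\min\{|A|,|B|\}-s_i$ disjoint paths.
\item At level $1\le i\le\ell$, a network $\cC_i$ from $X_i$ to a set $X'_{i-1}\subseteq X_{i-1}$ of size $m_{i-1}-3s_i$. Any set of at most $m_i/2+s_i$ vertices of $X_i$ is the set of starts of disjoint paths in $\cC_i$ that end in $X'_{i-1}$.
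\item Symmetrically, a network $\cC_i'$ from a set $Y'_{i-1}\subseteq Y_{i-1}$ of size $m_{i-1}-3s_i$ to $Y_i$. Any set of at most $m_i/2+s_i$ vertices of $Y_i$ is the set of ends of disjoint paths in $\cC'_i$ that start in $Y'_{i-1}$.
\end{enumerate}
The sets of inner vertices are disjoint from each other, from all $X_i$ and $Y_i$, and from $\{x_*,y_*\}$. Level $i$ has $O(\theta^{-1}m_i\ln(n/m_i))$ vertices and edges.
\end{lemma}

\begin{proof}
All named vertices are taken from $U$, and we use Lemma~\ref{lem:FP} throughout. For a path from $x$ to $y$ in (a), give $x$ a new child in the out-forest and $y$ one in the in-forest. Below these, grow complete binary trees of the same depth with between $b$ and $2b$ leaves. Take an edge between the leaf sets and prune. The resulting path has odd length $O(\ln n)$.

Now let $i\ge1$, $m=m_{i-1}$ and $s=s_i\ge m/60$. We describe a basic step for disjoint $X,Y\subseteq U$ of size at most $2m$. Choose $h$ with $N/100\le2^hm\le N/50$. Give each $x\in X$ a new child, and grow a complete binary out-tree of depth $h$ below it. Do the same with in-trees for $Y$. This adds at most $N/10$ edges to each forest. Any $s$ of these trees have at least $N/6000\ge2b$ leaves. Hence, for any $s$-element sets $A\subseteq X$ and $B\subseteq Y$, at least $b$ edges go from the leaves of $A$ to the leaves of $B$.

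Sample $\lceil4mn/b\rceil$ edges of $H$ independently and uniformly. They miss a given pair $(A,B)$ with probability at most $e^{-4m}$, and there are at most $2^{4m}$ pairs. So some sample misses no pair. Keep the sampled edges that go from an out-leaf to an in-leaf, together with their tree paths, and prune the rest. This is a network from $X$ to $Y$ of size $O(\theta^{-1}m\ln(n/m))$. Join $x\in X$ to $y\in Y$ in an auxiliary bipartite graph if a kept edge joins their trees. The auxiliary graph has an edge between any two $s$-element sets, and each of its matchings gives disjoint paths in the network.

For (c), choose $X'_{i-1}$ arbitrarily and apply the basic step from a fresh set $X$ of $m_i+s$ roots to $X'_{i-1}$. In the auxiliary graph, let $B\subseteq X$ be maximal with $|N(B)|\le|B|\le m-4s$. If $|B|\ge s$ then $|N(B)|>m-4s$, so $|B|<s$. By maximality, $|N(A)|\ge|A|$ for every $A\subseteq X\setminus B$ with $|A|\le m-5s$. Choose $X_i\subseteq X\setminus B$, and discard the other roots of $X$ and their trees. Since $m-5s\ge m_i/2+s$, Hall's theorem gives (c). Part (d) is symmetric. For (b), apply the basic step to $X_i,Y_i$ and take a maximal matching between $A$ and $B$.

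No vertex gets more than $31$ children in a forest. As the $m_i$ grow geometrically, the kept parts have total size $O(\theta^3\ln(1/\theta)n)\le N/10$. So there are enough roots, and Lemma~\ref{lem:FP} applies throughout.
\end{proof}

\section{On alternating paths}\label{sec:alt}

Let $D$ be a digraph and $F$ a set of vertex-disjoint non-loop edges of $D$. Write $z^-$ for the tail and $z^+$ for the head of $z\in F$, and extend this notation to sets. Define a digraph $D_F$ on $F$ by putting $z\to w$ when $z^-\to w^+$ in $D$. Thus paths in $D_F$ correspond to $F$-alternating paths. In this section we assume that $D_F$ contains sets and networks satisfying (a)--(d) and the disjointness in Lemma~\ref{lem:net}.

\subsection{Threading}

Suppose we are given a list of elements of $F$, together with $s$ initial and $s$ final vertices of $D$. To \emph{thread} the list, cut it into consecutive blocks of size $s$, the last possibly smaller, and make the following demands. We keep $s$ \emph{current ends}, starting with the initial vertices. For each block $B$ in turn, make a demand from $|B|$ of the current ends to $B^-$, and replace those ends by $B^+$. At the end, make a demand from the current ends to the final vertices. The demands do not depend on how earlier demands are met.

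We call the paths meeting the demands \emph{wires}. Suppose the wires are disjoint and have no internal vertex in $V(F)$. Together with the listed edges, they then form $s$ disjoint paths from the initial to the final vertices, which we call \emph{strands}. Every wire between two listed edges goes forward in the list.

We thread the following lists.
\begin{itemize}
\item At level $0$, list the inner vertices of the paths in (a), one path after another and each in its own order. Thread this list with a single strand from $y_*^+$ to $x_*^-$.
\item At level $i\ge1$, for each of $\cJ_i,\cC_i,\cC_i'$, list its vertices outside $X_i\cup Y_i$ in a topological order. Thread each of these three lists with $s_i$ strands. Divide $(Y_{i-1}\setminus Y'_{i-1})^+$ among them as initial vertices, and $(X_{i-1}\setminus X'_{i-1})^-$ as final vertices.
\end{itemize}
Note that $X'_{i-1}$ belongs to the list of $\cC_i$, and $Y'_{i-1}$ to that of $\cC'_i$. No vertex of $D$ occurs in two demands.

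\subsection{Switching}

To \emph{switch} along a path $z_0z_1\dots z_h$ of a network, add the edges $z_j^-z_{j+1}^+$ for $0\le j<h$. Then delete the edge $z_j^-z_j^+$ for each $z_j$ in the list of that network.

\begin{proposition}\label{prop:link}
Suppose all the above demands are met by disjoint wires with no internal vertex in $V(F)$. Let $Z_i$ be the vertex set of the strands of levels $0,\dots,i$. Then for every family $\cF$ of disjoint paths in $D-Z_i$, each starting in $Y_i^+$ and ending in $X_i^-$, there is a cycle in $D$ with vertex set $Z_i\cup V(\cF)$.
\end{proposition}

\begin{proof}
We use induction on $i$, and write $\leadsto$ for a wire. Let $i=0$, and consider a path $z_0\dots z_h$ from (a). Since $h$ is odd, switching along it turns the segment of the strand from $z_1^-$ to $z_{h-1}^+$ into the two paths
\[
z_1^-z_2^+\leadsto z_3^-z_4^+\leadsto\dots\leadsto z_{h-2}^-z_{h-1}^+
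\qquad\text{and}\qquad
z_0^-z_1^+\leadsto z_2^-z_3^+\leadsto\dots\leadsto z_{h-1}^-z_h^+ .
\]
Together they cover the old segment, and the first has the same ends as that segment. So the strand remains a path from $y_*^+$ to $x_*^-$, and we gain a path from $z_0^-$ to $z_h^+$. Different paths from (a) affect disjoint segments. Arrange the strand and the members of $\cF$ cyclically, and join the end of each to the start of the next by switching. This gives the cycle.

Let $i\ge1$, and note that $|\cF|\le m_i$. Split $\cF$ into families $\cF_1,\cF_2$ whose sizes differ by at most one. Starting from $\cF$ and the strands of level $i$, do the following.
\begin{enumerate}
\item By (b), switch along more than $\lfloor|\cF|/2\rfloor-s_i$ disjoint paths of $\cJ_i$. These go from elements $x$ such that $x^-$ is an end in $\cF_1$ to elements $y$ such that $y^+$ is a start in $\cF_2$.
\item At most $m_i/2+s_i$ ends $x^-$ of $\cF$ still have no out-edge. By (c), switch along disjoint paths of $\cC_i$ from all these $x$ to $X'_{i-1}$.
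\item In the same way, use (d) to give an in-edge to every remaining start of $\cF$.
\end{enumerate}
In the resulting digraph $\cF'$ all in-degrees and out-degrees are at most one. A vertex with no out-edge is either a final vertex of a strand, or is $x^-$ for the last element $x$ of a path in step 2. So all such vertices lie in $X_{i-1}^-$. Likewise, all vertices with no in-edge lie in $Y_{i-1}^+$.

We claim that $\cF'$ is acyclic. Divide its vertices into five groups, in the order
\[
\text{strands of }\cC_i',\qquad \cF_1,\qquad \text{strands of }\cJ_i,\qquad \cF_2,\qquad \text{strands of }\cC_i .
\]
Every edge between different groups goes forward, and $\cF_1,\cF_2$ contain no cycle. Consider a network with list $z_1,z_2,\dots$. Its initial vertices have no in-edge, and its final vertices no out-edge. The wires between listed edges, the surviving edges of $F$, and the added edges inside the group all go forward in the order $z_1^-,z_1^+,z_2^-,z_2^+,\dots$. For the added edges this holds because the list is a topological order. The claim follows.

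Thus $\cF'$ is a family of disjoint paths in $D-Z_{i-1}$ from $Y_{i-1}^+$ to $X_{i-1}^-$, with vertex set $V(\cF)\cup(Z_i\setminus Z_{i-1})$. The induction hypothesis finishes the proof.
\end{proof}

\section{Finishing the proof of Theorem~\ref{thm:det}}\label{sec:finish}

Let $D$ be a $(d,\e)$-expander on $n$ vertices. By replacing $\e$ with a fixed power of itself, we may assume it is smaller than any given absolute constant. Put
\[
\eta=\e^3/10^4,\qquad\theta=\eta^{25},\qquad L=\lceil\theta^{-5}\rceil,\qquad m=\lceil\theta^4n\rceil .
\]
All lower bounds that we need on $d$ and on $n\ge\e d$ are fixed powers of $1/\e$, so they hold if $K_0$ is large.

\medskip\noindent\textbf{Reserved sets.}
Take $C_1,\dots,C_L$ from Lemma~\ref{lem:part}, and list the vertices class by class. Let $Y$ be the first $m$ vertices and $X$ the last $m$. Call $C_i$ reserved if $L/4\le i\le3L/4$ and $\lceil10/\eta\rceil$ divides $i$. There are at least $\eta L/25$ reserved classes. From them form disjoint sets $W_1,W_2,W_3$ of $j=\lceil\eta^3L\rceil$ classes each, and $W_4,W_5$ of $j'=\lceil\eta L/100\rceil$ classes each. Using classes of one size for $W_1$ and $W_2$, we ensure $|W_1|=|W_2|$.

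\medskip\noindent\textbf{The networks.}
The matrix $D[W_1,W_2]$ is a $(2jd/L,\eta)$-expander, so it has a perfect matching $F$. The digraph $D_F$ has the same matrix up to a permutation of columns. Apply Lemma~\ref{lem:joined} to $D_F$ and to $D[W_3,W_3]$. We get subdivisions of joined digraphs $H$ and $H'$, respectively, each with at least $\theta n$ vertices.

Apply Lemma~\ref{lem:net} to $H$ and pass to the subdivision. Since edges become paths of odd length at most $1/\theta$, properties (a)--(d) persist in $D_F$. Level $i$ now has $O(\theta^{-2}m_i\ln(n/m_i))$ vertices. Make the demands of Section~\ref{sec:alt}. Make two more, one from $m$ vertices of $Y_\ell^+$ to $Y$, and one from $X$ to $m$ vertices of $X_\ell^-$.

A list of length $T$ with $s$ strands gives at most $T/s+2$ demands, each of size at most $s$. Hence the sizes $k$ of all the demands satisfy
\begin{equation}\label{eq:cost}
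\sum k\log_2(6n/k)=O\Big(\theta^{-2}\sum_{i\le\ell}m_i\ln^2(n/m_i)\Big)
=O\big(\theta^2\ln^2(1/\theta)\,n\big)\le\theta n/10 .
\end{equation}

\medskip\noindent\textbf{The wires.}
Let $S$ and $S'$ be the sets of all demanded starts and ends. Let $U\subseteq W_3$ be the root set of $H'$. By \eqref{eq:cost} it has disjoint subsets $U_1,U_2$ of size $|S|=|S'|$. The set $W_1\cup W_2\cup W_3\cup X\cup Y$ meets at most $\eta j'$ classes, so $W_4\cup S$ and $W_4\cup U_1$ are $j'$-sets. A perfect matching in $D[W_4\cup S,\,W_4\cup U_1]$ contains $|S|$ disjoint paths from $S$ to $U_1$ with internal vertices in $W_4$. Similarly, there are $|S'|$ disjoint paths from $U_2$ to $S'$ through $W_5$.

These paths translate our demands into demands in $U$. By \eqref{eq:cost} and Lemma~\ref{lem:wires}, those can be met in $H'$, and hence in its subdivision. So all our demands are met by disjoint wires with internal vertices in $W_3\cup W_4\cup W_5$.

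\medskip\noindent\textbf{The remaining vertices.}
From the list of $V(D)$ delete $Z_\ell$ and the wires of the two extra demands, but keep $X$ and $Y$. Only vertices of reserved classes are deleted. Call the remaining list $v_1,\dots,v_{n'}$. An interval of length $h\ge m/2$ in this list contains at least $(1-\eta/4)hL/n$ whole classes, and meets at most $(1+\eta/4)hL/n$ classes. This is because reserved classes are at least $10/\eta$ apart and $hL/n\ge1/(2\theta)$. By Lemma~\ref{lem:part}, there is a perfect matching from any such interval to any other of the same length.

Write $n'-m$ as a sum of integers in $[m/2,m]$, and start with the $m$ one-vertex paths of $Y$. If the current ends are $v_{a+1},\dots,v_{a+m}$ and the next summand is $h$, match $v_{a+1},\dots,v_{a+h}$ to $v_{a+m+1},\dots,v_{a+m+h}$. This increases $a$ by $h$. We finish with $m$ disjoint paths from $Y$ to $X$ that cover the list. With the wires of the two extra demands, they become paths from $Y_\ell^+$ to $X_\ell^-$ that cover $V(D)\setminus Z_\ell$. Proposition~\ref{prop:link} gives a Hamilton cycle.\qed

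\section{Packing}\label{sec:pack}

We prove Proposition~\ref{prop:pack}. Choose $\theta$ small in terms of $\e$, then $\alpha$ small in terms of $\theta$, and then $C$ large in terms of $\alpha$ and $K$. Implied constants may depend on $\e$ and $\theta$.

We remove Hamilton cycles in rounds, decreasing $r$ and $k$ by two for each cycle. Thus $s=r-k\ge C$ is fixed, $S$ stays $(k,K)$-scattered, and $G'=G-S$ has degrees $r\pm2\alpha s$. By Lemma~\ref{lem:suff}(ii), initially $\Phi(G')\ge\e^2r$. We will maintain
\begin{equation}\label{eq:inv}
\Phi(G')\ge\e^2r/2 .
\end{equation}
Then $G'$ is always a $(2r,\e^2/40)$-expander, and once $k\le4\theta r$ we finish by Lemma~\ref{lem:greedy}. So assume $k>4\theta r$. We describe one round. The use of Hamilton paths on a set of classes follows Ferber, Fox and Jain~\cite{FFJ}.

\medskip\noindent\textbf{Splitting.}
Take $G_1\subseteq G'$ from Lemma~\ref{lem:sample}, and let $G_0=G'\setminus G_1$. Let $L$ be the largest even integer up to $r^{1/20}$. Choose a set $S'$ of fewer than $L$ vertices of $G'$ so that $L$ divides the order of $G'-S'$. By Lemmas~\ref{lem:suff}(ii) and~\ref{lem:stable}, $G_i-S'$ is a $(2r,\e_i)$-expander for $i=0,1$. Here $\e_0$ depends only on $\e$, and $\e_1$ only on $\e$ and $\theta$.

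Apply Lemma~\ref{lem:part} to both graphs. Let $\mathcal Q$ consist of all $G_1$-neighbourhoods with $S'$ removed and, for each $u\in S$, a set of $k-K-L$ of its neighbours outside $S\cup S'$. The classes have equal sizes. Put
\[
\xi=2\alpha s/r+r^{-1/20},\qquad \bar h=\theta r/L,\qquad h=\lfloor(1-C_1\xi)\bar h\rfloor,
\]
where $C_1=C_1(\e_1)$ is large. Every vertex of $G'$ has $(1\pm\xi)\bar h$ neighbours in each class in $G_1$. Every vertex of $S$ has at least $3\bar h$ neighbours in each class in $G$.

The degrees in $G_1[C_i,C_j]$ exceed $h$ by amounts between $(C_1-1)\xi\bar h$ and $(C_1+2)\xi\bar h$. By Lemma~\ref{lem:flow} we can delete exactly these excesses. The result is $h$-regular, so each pair of classes carries $h$ edge-disjoint perfect matchings of $G_1$.

\medskip\noindent\textbf{Closing the cycles.}
By Walecki's construction, $K_L$ decomposes into $L/2$ Hamilton paths. Each class is an end of exactly one of them. Fix one, with end classes $C_a$ and $C_b$. The matchings along it form $h$ edge-disjoint linear forests, each covering $G'-S'$ by paths from $C_a$ to $C_b$. We complete these forests one at a time.

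For each $u\in S\cup S'$ in turn, join a free end in $C_b$ through $u$ to the free start of a different path in $C_a$. We use unused edges, and for $u\in S'$ only edges of $G_1$. This is possible because $u$ has more than $h+K+L+1$ permitted edges into each class. At most $h$ of these have been used, at most $K+L$ lead to vertices already taken, and at most one would close a cycle.

We now have a spanning linear forest of $G$. Form a digraph on its paths, using the unused edges of $G_0[C_b,C_a]$ from ends to starts. The matrix $G_0[C_b,C_a]$ is a $(4r/L,\e_0^3/10^4)$-expander, and each line sum has dropped by at most $h+K+L\le2\theta r/L$. Since $\theta$ is small in terms of $\e_0$, Lemma~\ref{lem:stable} and Theorem~\ref{thm:det} give a Hamilton cycle of this digraph, and hence of $G$.

\medskip\noindent\textbf{The invariant.}
The round removes $hL/2$ cycles, so $r$ becomes $r-hL=(1-\theta+O(\xi))r$. At most $h$ edges of $G_0$ are used at any vertex. The new value of $\Phi(G')$ is therefore at least $(1-\theta)\Phi(G')-r^{2/3}-h$. Hence $\Phi(G')/r$ drops by $O(\xi)$. In each round $r$ is multiplied by at most $1-\theta/2$, and always $r\ge s\ge C$. So the sum of $\xi$ over all rounds is $O(\alpha+C^{-1/20})$, and \eqref{eq:inv} is maintained.\qed

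\section{The graph at the hitting time}\label{sec:process}

\subsection{A first moment lemma}

Each pair of vertices carries an independent clock, which determines its presence in all the random graphs below. Let $0<c_1\le1$ be constant and $K=\lceil2/c_1\rceil$. Let $S$ be a random set such that the event $u\in S$ depends only on the clocks at $u$.

For a set $Z\ni u$, consider the event that some resetting of the clocks inside $Z$ puts $u$ in $S$. If this has probability at most $w$ whenever $|Z|\le3K$, we say that $u\in S$ has \emph{robust probability} at most $w$. For fixed $Z$ these events are independent of each other and of the clocks inside $Z$. When $S$ is defined by a degree threshold, it is enough to shift that threshold by $3K$.

\begin{lemma}\label{lem:first}
Let $G_1$ have independent edges and expected degrees at most $n^{o(1)}$. Suppose that $u\in S$ and $u\in\Lambda$ have robust probabilities at most $n^{-c_1}$ and $w_u$, where $\sum_uw_u\le n^{c_1/2}$. Then whp every ball of radius two in $G_1$ contains at most $K$ vertices of $S$, and no vertex of $\Lambda$ is within distance four in $G_1$ of another vertex of $S$.
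\end{lemma}

\begin{proof}
If the first statement fails, $G_1$ contains a tree on at most $2K+1$ vertices, $K$ of which lie in $S$. The expected number of such trees is at most $n^{1+o(1)-c_1K}$. The expected number of paths violating the second statement is at most $n^{o(1)-c_1}\sum_uw_u$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

As in \cite{Joh}, scale $R$ so that $\sum_ue^{-d_R(u)}=1$. In both cases this gives $d=\Theta(\ln n)$. Hence $\min_ud_R(u)=\Omega(\ln n)$, $d_R(V)=O(n\ln n)$ and $\|R\|=O(1)$. Put $h(u)=\min\{d_R(u),2\ln n\}$.

\begin{lemma}\label{lem:core}
Some rate matrix $R'\le R$ is a $(\Theta(\ln n),\Omega(1))$-expander. Moreover, for every constant $\zeta>0$ there is a rate matrix $R''$ with $R'\le R''\le R$ and $(1-\zeta)h(u)\le d_{R''}(u)=O(\ln n)$ for all $u$.
\end{lemma}

\begin{proof}
In case (i) take $R'=R''=R$. In case (ii) we use the notation of \eqref{eq:RM}, with $\lambda=\lambda(R)$ and $\sigma(B)=d_R(B)/d_R(V)\ge|B|/(bn)$. The spectral bound in $L^2(\sigma)$, applied to $\mathbf 1_A/\sigma$ and $\mathbf 1_B$, gives the mixing inequality of \cite{Joh}:
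\begin{equation}\label{eq:mix}
\big|M(A,B)-|A|\sigma(B)\big|\le\lambda\sqrt{bn|A|\sigma(B)} .
\end{equation}
We claim that for some constant $\nu=\nu(\zeta)\in(0,1)$,
\begin{equation}\label{eq:small}
M(A,B)\le\zeta|A|\qquad\text{whenever }|A|\le\nu n\text{ and }|B|\le2|A| .
\end{equation}
This is trivial if $2|A|\|M\|\le\zeta$. Otherwise \eqref{eq:RM} and \eqref{eq:mix} give
\[
M(A,B)/|A|\le2b\nu^{1-2\alpha}+2b\lambda\,(2n\|M\|/\zeta)^\alpha .
\]
The last term is $O(\lambda^{\gamma/(\alpha+\gamma)})=o(1)$, which proves \eqref{eq:small}.

It follows that $M(A,B)\le\zeta|A|+|B|/\nu$ for all $A,B$. Indeed, this is trivial unless $0<|B|<\nu|A|$, and then we average \eqref{eq:small} over the $|B|$-element subsets of $A$. By max-flow min-cut, some $0\le W\le M$ has row sums $1-\zeta$ and column sums at most $1/\nu$. Set
\[
R_\zeta(u,v)=\max\{h(u)W(u,v),\,h(v)W(v,u)\}\le R(u,v).
\]
Its row sums are $O(\ln n)$, and the sum at $u$ is at least $(1-\zeta)h(u)$.

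Now fix $\nu=\nu(1/4)$, and call $u$ light if $d_R(u)\le2bd/\nu$. At most $\nu n/2$ vertices are not light. Let $R'$ equal $R$ on pairs of light vertices, and $R_{1/4}$ elsewhere. For \eqref{eq:E} it suffices to show $R'(A,B)=\Omega(|A|\ln n)$ when $|A|\le|B|$ and $|\ol B|\le2|A|$. If $|A|\le\nu n$, this holds since $W(A,B)\ge|A|/2$ by \eqref{eq:small} with $\zeta=1/4$. Otherwise apply \eqref{eq:mix} to the light parts of $A$ and $B$. Finally let $R''=\max\{R',R_\zeta\}$.
\end{proof}

Couple the processes monotonically, using one standard exponential clock for each pair. Let $G_0=G_{R'}(1/2)$ and $P=\mathbb EG_0$. The entries of $P$ are within a constant factor of those of $R'$. After renaming constants, $P$ is a $(d,\e)$-expander with $d=\Theta(\ln n)$, and whp $G_0$ has maximum degree at most $d$. Let
\[
S=\{u:d_{G_0}(u)<d_P(u)-\e^2d/200\}.
\]
By the Chernoff bound, $u\in S$ has robust probability at most $n^{-c_1}$ for some constant $c_1>0$. Choose $\zeta$ small in terms of $c_1$, and in case (ii) also of $\gamma$. Take $R''$ from Lemma~\ref{lem:core}.

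Let $X$ be a sum of independent indicators with means $1-e^{-r_i}$, where $r_i=O(1)$, and let $y=\sum r_i$. Then $\Pr\{X=j\}\le e^{-y}O(y)^j/j!$. So for a small constant $c'>0$,
\begin{equation}\label{eq:tail}
\Pr\{X\le c'y\}\le e^{-(1-\zeta)y}.
\end{equation}
Let $c>0$ be small, and let $\Lambda$ be the set of vertices of degree less than $2c\ln n$ in $G_{R''}(1-\zeta)$. Then $\Lambda\subseteq S$. By \eqref{eq:tail}, $u\in\Lambda$ has robust probability at most $w_u=e^{-(1-3\zeta)h(u)}$. Splitting the sum according to whether $d_R(u)\le2\ln n$ gives
\[
\sum_uw_u\le\sum_uw_ud_R(u)\le n^{7\zeta}.
\]
Also, \eqref{eq:finner} and \eqref{eq:tail} show that whp $1-\zeta\le\tau_k\le2$ for all $1\le k\le c\ln n$.

Let $G_1=G_{R''}(2)$. Obtain $G^*$ from $G_1$ by adding all edges of $G_R(2)$ that meet $\Lambda$. We claim that whp no path of length at most four in $G^*$ joins $u\in\Lambda$ to another vertex $v\in S$. In case (i), $G^*=G_1$ and this is Lemma~\ref{lem:first}. In case (ii), a shortest such path has no internal vertex in $S$. So either all its edges but the first lie in $G_1$, or $v\in\Lambda$ and all but the first and last do. The expected numbers of such paths are at most $n^{7\zeta-c_1+o(1)}$ and $n^{14\zeta+o(1)}\|R\|$. Both are $o(1)$.

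A ball of radius two in $G^*$ that misses $\Lambda$ is a ball in $G_1$. Hence, by the claim and Lemma~\ref{lem:first}, whp $S$ is $(k,K)$-scattered in $G^*\cap G_R(\tau_k)$ for all $k\le c\ln n$. This graph contains $G_0$. By \eqref{eq:bvh} and Lemma~\ref{lem:stable}, whp $G_0-S$ is a $(d,\e^2/100)$-expander. For small $c$, Lemma~\ref{lem:greedy} completes the proof.\qed

\subsection{Proof of Theorem~\ref{thm:reg}}

Assume $\e\le1/2$. Give the edges of $\Gamma=\Gamma_n$ independent uniform clocks in $[0,1]$. Let $\Gamma(p)$ be the graph at time $p$, and let $X_p\sim\mathrm{Bin}(d,p)$. Put $\omega=\ln\ln n$, and define $p_0<p_1$ by
\[
\Pr\{X_{p_0}<k\}=\omega/n,\qquad \Pr\{X_{p_1}<k\}=1/(\omega n).
\]
By \eqref{eq:finner} and a union bound, whp $p_0\le\tau_k\le p_1$. Write $q=1-p_0$, $r=dp_0$ and $x=r-k$. By Lemma~\ref{lem:suff}(i), $P=p_0\Gamma$ is a $(2r,\e/4)$-expander. Let $\e_1=\e^2/1600$, and take $\alpha\le\e_1/16$ from Proposition~\ref{prop:pack} applied with $\e_1$.

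Since $q^d\le\omega/n\le2^dq^{\e d}$, we have
\begin{equation}\label{eq:q}
2^{-1/\e}n^{-1/(\e d)}\le q\le n^{-1/(2d)} .
\end{equation}
We claim that for some $c_1>0$ depending only on $\e$,
\begin{equation}\label{eq:atyp}
\Pr\{|X_{p_0}-r|>\alpha x/4\}\le n^{-c_1}.
\end{equation}
Let $c_0$ be small in terms of $\alpha\e$. If $d\le c_0\ln n$, then \eqref{eq:q} gives $q\le\alpha\e/8$ and $x\ge\e d/2$. The event in \eqref{eq:atyp} then requires $\alpha\e d/8$ missing edges. Its probability is at most $2^dq^{\alpha\e d/8}\le n^{c_0-\alpha\e/16}$.

If $d>c_0\ln n$, then $q=\Omega(1)$. Stirling's formula, with relative entropy bounded by the $\chi^2$-divergence, gives
\[
\omega/n\ge\Pr\{X_{p_0}=k-1\}\ge(2d)^{-1/2}\exp\big(-(x+1)^2/(rq)\big).
\]
Since $0<x+1\le r$, we get $x=\Omega(\sqrt{r\ln n})$ and $r=\Omega(\ln n)$. The Chernoff bound now gives \eqref{eq:atyp}. In both cases $x$ exceeds any given constant once $d_0$ and $n$ are large.

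\medskip\noindent\textbf{The case $k\le\ln^4n$.}
Here $dp_1=O(\ln^4n)$. Let $S$ be the set of vertices whose degree in $\Gamma(p_0)$ is not $r\pm\alpha x/2$. Let $\Lambda\subseteq S$ consist of those of degree less than $k+3K$. The ratio $\Pr\{X_{p_0}=i+1\}/\Pr\{X_{p_0}=i\}$ is at most $r/q$. So by \eqref{eq:q},
\[
\Pr\{X_{p_0}<k+6K\}\le n^{-1+6K/(\e d)+o(1)} .
\]
For large $d_0$, Lemma~\ref{lem:first} therefore applies with $G_1=\Gamma(p_1)$.

Let $G$ consist of $\Gamma(p_0)$ and the edges of $\Gamma(\tau_k)$ that meet $\Lambda$. Whp $S$ is $(k,K)$-scattered in $G$, and $d_G(v)=r\pm\alpha x$ for $v\notin S$. By Lemma~\ref{lem:stable}, $G-S=\Gamma(p_0)-S$ is a $(2r,\e_1)$-expander. Here we take $Q=\Gamma$ if $d\le c_0\ln n$, and otherwise we take $Q=\Gamma(p_0)$ and use \eqref{eq:bvh}. Proposition~\ref{prop:pack} gives $G\in\cA_k$.

\medskip\noindent\textbf{The case $k>\ln^4n$.}
Let $C\ge2/\alpha$ be an integer that works in Proposition~\ref{prop:pack} with $K=1$. By the Chernoff bound, $dp_1-k=O(\sqrt{k\ln n})$. Thus $x=\Theta(\sqrt{k\ln n})=o(r)$, and whp all degrees are $r\pm O(x)$ throughout $[p_0,p_1]$. For $p$ in this interval and $|i-k|\le x$,
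\[
\frac{\Pr\{X_p=i+1\}}{\Pr\{X_p=i\}}=\frac{(d-i)p}{(i+1)(1-p)}=1+O(x/k).
\]
Comparing with the $\lfloor k/x\rfloor$ values just below $k$, we get
\[
\Pr\{|X_p-k|\le C+1\}=O\big(\omega x/(kn)\big).
\]

A vertex $u$ reaches degree $k$ during $[p_0,p_1]$ with probability at most $\omega/n$. Condition on the clocks at $u$, which affects any other degree by at most one. Summing over ordered pairs, the probability that some other vertex has degree in $[k,k+C)$ at such a moment is $O(\omega^2x/k)=o(1)$. So whp $\Gamma(\tau_k)$ has one vertex $u_0$ of degree $k$, and all other degrees are at least $k+C$. Also, whp at most $\omega^2$ vertices have degree less than $k+C$ in $\Gamma(p_0)$. Obtain $G$ from $\Gamma(p_0)$ by adding all edges of $\Gamma(\tau_k)$ at these vertices. By \eqref{eq:bvh}, $\|G-P\|_{\op}=O(x)$.

Let $T$ be the set of vertices of degree $r\pm\alpha x$ in $\Gamma(p_0)$. Let $Y_v$ count the neighbours of $v$ in $\Gamma(p_0)$ that lie outside $T$. Condition on the clocks at $v$, and suppose $v$ has at most $2r$ neighbours. Finner's inequality and \eqref{eq:atyp} give $\mathbb Ee^{Y_v}\le\exp(O(rn^{-c_1}))$. Hence whp $Y_v\le r/\ln n$ for all $v$. So in $G$ every vertex has $r-o(r)$ neighbours in $T$ and $o(r)$ outside $T$. By Lemma~\ref{lem:stable}, $G[T,T]$ is a $(2r,\e_1)$-expander.

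We now remove the excess $s(v)=\max\{d_G(v)-k-C,0\}=O(x)$ from each degree. Each $v\notin T$ spreads weight $s(v)$ evenly over its edges to $T$. A vertex of $T$ receives weight $o(x)$ in this way, so its remaining excess is $(1\pm2\alpha)x$. Lemma~\ref{lem:flow} gives a matrix $0\le W\le G[T,T]$ with these remaining excesses as line sums. Use $(W+W^{\mathsf T})/2$ as the edge weights inside $T$. The total weight at each $v$ is now $s(v)$. Apply Beck--Fiala rounding and delete the edges rounded to $1$.

In the resulting graph $G'$ the vertex $u_0$ has degree $k$, and all other degrees are $k+C\pm2$. By Lemma~\ref{lem:stable} with $Q=G$, the graph $G'-u_0$ is a $(2r,\e_1)$-expander, and hence a $(2(k+C),\e_1)$-expander. Proposition~\ref{prop:pack}, with $S=\{u_0\}$ and $k+C$ in place of $r$, gives $G'\in\cA_k$.\qed

\section{Proofs for Section~\ref{sec:prelim}}\label{sec:proofs}

\subsection{Expanders}

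We begin with two observations. First, if $P$ is a $(d,\e)$-expander and $|B|\le0.7n$, then \eqref{eq:E} gives
\begin{equation}\label{eq:fact1}
P(A,\ol B)\ge\e d\big((1+0.3\e)|A|-|B|\big).
\end{equation}
In particular, at most $(1-\e/6)|B|$ rows have weight less than $\e^2d/10$ outside $B$.

Second, a matrix with line sums at most $d$ is a $(d,\e)$-expander if it and its transpose satisfy the following condition.
\begin{itemize}
\item[$(*)$] For every set $B$ of at most $0.6n$ columns, at most $(1-\e)|B|$ rows have weight less than $2\e d$ outside $B$.
\end{itemize}
Indeed, in \eqref{eq:E} we may assume $|A|\le|B|$ and $|\ol B|\le(1+\e)|A|$. Then $|\ol B|\le0.6n$, and
\[
P(A,B)\ge2\e d\big(|A|-(1-\e)|\ol B|\big)\ge\e d\big((1+\e)|A|-|\ol B|\big).
\]

\begin{proof}[Proof of Lemma~\ref{lem:suff}]
(i) Let $a=|A|/n$ and $b=|B|/n$. The spectral bound and the AM--GM inequality give
\[
\frac{P(A,B)}{dn}\ge ab-(1-\e)\sqrt{ab(1-a)(1-b)}\ge\e ab+\frac{1-\e}2(a+b-1).
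\]
We may assume $\max\{a,b\}\ge0.4$, since otherwise the right side of \eqref{eq:E} is negative. The bound is then at least $\frac{1-\e}2(a+b-1+0.8\e\min\{a,b\})$, which suffices.

(ii) If $|A|+|B|\le n$ and, say, $|A|\ge|B|$, then \eqref{eq:E} gives $P(A,\ol B)\ge\e^2d|A|$. For the converse, suppose $(*)$ fails at $B$ with parameters $(2r,\phi/20)$. Take a set $A$ of $\lfloor(1-\phi/20)|B|\rfloor+1$ offending rows, so that $2P(A,\ol B)<0.4\phi r|A|$. Since $\partial_P(A,B)=\partial_P(\ol A,\ol B)$ and $2|A|+|B|\le2n$, we have $\partial_P(A,B)\ge\phi r|A|$. Now $2P(A,\ol B)$ equals $\partial_P(A,B)$, plus the row sums of $A$, minus the column sums of $B$. This is at least $0.7\phi r|A|$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stable}]
Suppose $(*)$ fails for $Q'$ at $B$, and let $A$ be the set of offending rows. Then $|A|>(1-\e')|B|$, and
\[
P(A,B)\ge Q'(A,B)-\e'd\sqrt{|A||B|}\ge d_P(A)-5\e'd|A| .
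\]
So $P(A,\ol B)\le0.05\e^2d|A|$, which contradicts \eqref{eq:fact1}. The transpose is treated in the same way.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:flow}]
Let $f$ and $g$ be the prescribed row and column sums. By max-flow min-cut, it suffices to check $P(A,B)\ge f(A)-g(\ol B)=g(B)-f(\ol A)$. By symmetry let $|A|\le|B|$. If $f(A)>g(\ol B)$ then $|\ol B|\le2|A|$, and so $f(A)-g(\ol B)\le h(|A|-|\ol B|+\e|A|)\le P(A,B)$.
\end{proof}

\subsection{Splitting an expander}

We use the local lemma in the following form, for $d\ge10^{100}$. Suppose each bad event has an integer \emph{size} $j\ge1$, has probability at most $\exp(-jd^{1/5})$, and depends on at most $jd^2$ of a family of independent variables. Suppose each variable affects at most $d^{20j}$ events of size $j$. Then with positive probability no bad event occurs. To see this, give an event of size $j$ the weight $\exp(-jd^{1/5}/2)$ in the asymmetric local lemma.

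The first proof below is the argument of Frieze and Molloy~\cite{FM}. The second combines it with Sapozhenko's idea~\cite{Sap} of approximating a set by the neighbourhood of a small subset.

\begin{proof}[Proof of Lemma~\ref{lem:sample}]
Keep each edge with probability $\theta$. The quantity $\partial_G(A,B)$ counts the edges leaving $A\sqcup B$ in the bipartite double cover of $G$. It is additive over the components induced by $A\sqcup B$, so we need only consider connected sets. For a connected set of size $j$, $\partial_{G_1}(A,B)$ is a sum of at most $2rj$ independent terms in $[0,2]$. Its estimate fails with probability at most $2\exp(-jr^{1/3}/4)$. The local lemma applies with $d=2r$. Degrees are the case $j=1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:part}]
Cut $V$ into blocks of size $L$, the last possibly smaller. Map the blocks to the classes by independent uniform injections. For $T\subseteq V$ put
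\[
B_T=N^+(T),\qquad A_T=\{a:|N^+(a)\setminus B_T|<\e^2d/10\}.
\]
Each $a\in A_T$ has at least $\e d/2$ out-neighbours in $B_T$. So both sets have size at most $2|T|d/\e$. We require (i), and also
\begin{equation}\label{eq:test}
|Q\cap C_i|=|Q|/L\pm|T|d^{3/4}\qquad\text{for all $T$, all $i$, and }Q\in\{A_T,B_T\}.
\end{equation}
We require \eqref{eq:test} for the reversed digraph as well, and for the second digraph and its reverse if there is one.

Split $T$ into its components in the fourth power of the underlying graph of $D$. Then $A_T$ and $B_T$ are the disjoint unions of the corresponding sets for the components. So it is enough to consider connected $T$. The failure of \eqref{eq:test} for such a $T$ is a bad event of size $|T|$. By Hoeffding's inequality its probability is at most $4L\exp(-\e|T|d^{1/2})$. It depends only on blocks with a vertex within distance two of $T$. A given block is this close to at most $L(2d+1)^2(e(2d+1)^4)^j$ connected sets of size $j$. Each member of $\mathcal Q$ gives a further event of size one. The local lemma now provides the partition.

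Let $Z,Z'$ be $j$-sets of equal size, and put $\rho=j/L$. Note that $Ld^{3/4}\le\eta d$. Taking $|T|=1$ in \eqref{eq:test} shows that $D[Z,Z']$ has line sums at most $2\rho d$. We verify $(*)$. Let $B\subseteq Z'$ with $|B|\le0.6|Z'|$, and let $A$ be the set of vertices in $Z$ with fewer than $4\eta\rho d$ out-neighbours in $Z'\setminus B$.

Build $T\subseteq A$ greedily, adding a vertex as long as some vertex enlarges $B_T$ by at least $\e^2d/10$. Then $A\subseteq A_T$ and $\eta d|T|\le\e|B_T|/1000$. By \eqref{eq:test},
\[
|B|\ge|B_T\cap Z'|-4\eta\rho d|T|\ge\rho\big(|B_T|-5\eta d|T|\big)\ge(1-\e/200)\rho|B_T| .
\]
Since $|Z'|\le1.1\rho n$, this gives $|B_T|\le0.7n$. So $|A_T|\le(1-\e/6)|B_T|$ by \eqref{eq:fact1}. Using \eqref{eq:test} again,
\[
|A|\le|A_T\cap Z|\le(1+\eta)\rho\big(|A_T|+\eta d|T|\big)\le(1-\eta)|B| .
\]
The transpose is treated in the same way.
\end{proof}

\subsection{Joined subdivisions}

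Random walks are also used to find connecting paths in \cite{BJ}. Here we need them only at a length that is independent of $n$.

\begin{proof}[Proof of Lemma~\ref{lem:joined}]
Let $D$ be the digraph. By Lemma~\ref{lem:flow} with $h=\e d$, there is a matrix $0\le W\le D$ such that
\[
M=\frac{\e}{4d}D+\frac1{\e d}W
\]
is doubly stochastic. The entries of $M$, and hence of all its positive powers, are at most $\kappa=2/(\e d)\le2\e^{79}$. By Lemma~\ref{lem:suff}(ii), $\Phi(M)\ge\e^3/8$. Apply Cheeger's inequality to the chain $\left(\begin{smallmatrix}0&M\\M^{\mathsf T}&0\end{smallmatrix}\right)$. It shows that the second singular value of $M$ is at most $1-\e^6/128$.

Put $\delta=\e^{20}$, and take an odd $t\in[\e^{-7},2\e^{-7}]$. Then $(1-\e^6/128)^t\le\beta\delta/4$. Let $U$ contain each vertex independently with probability $\delta$. Independently, sample $s=\lceil800n/(\beta^2\delta)\rceil$ walks of length $t$, each with a uniform start and transition matrix $M$.

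With probability at least $0.9$ we have $\delta n/2\le|U|\le2\delta n$. Condition on such a $U$. If $A,B\subseteq U$ have size at least $\beta|U|$, a walk goes from $A$ to $B$ with probability at least
\[
\frac{|A||B|}{n^2}-\frac{\beta\delta}4\cdot\frac{\sqrt{|A||B|}}n\ge\frac{\beta^2\delta^2}8 .
\]
So, except with probability at most $4^{2\delta n}e^{-12\delta n}$, at least $50\delta n$ walks go from $A$ to $B$ for every such pair.

Among the walks with both ends in $U$, discard those that repeat a vertex. Then discard those with an internal vertex in $U$, and those that share an internal vertex with another remaining walk. With no conditioning on $U$, the expected number discarded is at most
\[
st^2\kappa+st\delta^3+\frac{s^2t^2\delta^4}n+\frac{4s^2t^2\kappa}n=O(\e^5\delta n).
\]
The third term counts pairs of paths with a common internal vertex and four distinct ends. The fourth counts pairs that also share an end. In that case the second walk visits two given vertices at two given distinct times, which has probability at most $\kappa/n$.

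Hence there is an outcome with the above properties in which fewer than $\delta n$ walks are discarded. Keep at most one surviving path for each ordered pair of ends. These paths form a subdivision of a joined digraph $H$ on $U$. Each has its own internal vertex, so $e(H)\le n$.
\end{proof}

\end{document}
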